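\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{MainThm}{Theorem}
\newtheorem{MainLem}[MainThm]{Lemma}
\newtheorem{MainCoro}[MainThm]{Corollary}
\newtheorem{CiteThm}{Theorem}[section]
\newtheorem{proposition}[CiteThm]{Proposition}
\newtheorem{lemma}[CiteThm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[CiteThm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[CiteThm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{R}\mathbf{P}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Cone}{\mathcal{C}}
\newcommand{\Weyl}{\mathfrak{a}^+}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ent}{Ent}


\title[Directional growth in Hilbert geometry]{Directional volume growth of Hilbert metrics and growth of discrete groups in $\PGL(n+1,\R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

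\begin{abstract}
The Hilbert distance between two points of a proper convex domain of $\RP^n$ can be refined into a vector of the Weyl chamber of $\PGL(n+1,\R)$. We exhibit $n$ linear forms $\varphi_0,\dots,\varphi_{n-1}$ in this vector with the following property: in any proper convex domain, the integral of $e^{-\varphi_k}$ over an annulus of a suitable fixed width lies between two positive constants depending only on $n$.

As a first consequence, the entropy inequality conjectured by Colbois and Verovic and proved by Tholozan becomes a two-sided estimate. When weighted by an explicit measure of eccentricity, the volume of a ball of radius $R$ is of order exactly $e^{(n-1)R}$ in every Hilbert geometry. We also find the largest possible volume growth in each direction of the Weyl chamber.

The second consequence concerns discrete groups preserving a proper convex domain. Their growth indicator is at most $\min_k\varphi_k$, and it touches each of the $n$ forms when the action is cocompact. Among strongly convex cocompact groups, the cocompact ones are those for which one of the $\varphi_k$ has critical exponent $1$.
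\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

By a \emph{proper convex domain} of $\RP^n$, $n\geq 2$, we mean a non-empty open set $\Omega$ which is convex and bounded in some affine chart. It carries two projectively invariant metrics: the Hilbert metric, whose distance we denote by $d^H$, and the Riemannian Blaschke metric. They are uniformly comparable \cite{BenoistHulin}. All volumes below are computed with the second one.

The \emph{volume entropy} $\Ent(\Omega)$ is the upper exponential growth rate of the volume of the Hilbert balls $B(o,R)$. It equals $n-1$ when $\partial\Omega$ is regular enough \cite{ColboisVerovic, BBV}. Crampon \cite{Crampon} showed that it is at most $n-1$ for divisible strictly convex domains, and Tholozan \cite{Tholozan} proved this for all domains, which settled a conjecture of Colbois and Verovic. Vernicos and Walsh \cite{VernicosWalsh} later gave another proof.

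Tholozan's theorem leaves two questions open. Many domains have entropy less than $n-1$, and one would like to know what accounts for the difference. Moreover, $\PGL(n+1,\R)$ has rank $n$, so the relative position of two points is described by $n$ numbers, of which the Hilbert distance is only one. One would like to control the growth in each direction, as Potrie and Sambarino did for Hitchin representations \cite{PotrieSambarino}. We answer both questions for arbitrary convex domains.

\subsection{A lemma on annuli}

Consider the Weyl chamber
\[\Weyl=\Big\{a=(a_0,\dots,a_n)\in\R^{n+1}\ \Big|\ a_0\geq\dots\geq a_n,\ \sum a_i=0\Big\}~.\]
To two points $o,x\in\Omega$ we associate in section \ref{ss:VectorDistance} a \emph{vector distance} $\mu(o,x)\in\Weyl$. If $\gamma$ is a projective automorphism of $\Omega$, then $\mu(o,\gamma o)$ is the Cartan projection of $\gamma$, i.e.\ the list of the logarithms of its singular values. In general $d^H(o,x)=\frac12(\mu_0-\mu_n)$ up to a bounded error, and the other coordinates record the shape of the unit ball around $x$, seen in an affine chart centered at $o$.

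For $0\leq k\leq n-1$, set
\[\varphi_k(a)=\sum_{i=1}^{k}(a_0-a_i)+\sum_{i=k+1}^{n-1}(a_i-a_n)~.\]
These forms are non-negative on $\Weyl$. Our results rest on the following estimate.

\begin{MainLem}\label{l:Main}
There exist $r,C>0$, depending only on $n$, such that for every proper convex domain $\Omega\subset\RP^n$, every $o\in\Omega$, every $k$ and every $R\geq0$,
\[\frac1C\leq\int_{R\leq d^H(o,x)\leq R+r}e^{-\varphi_k(\mu(o,x))}\,\mathrm{d}x\leq C~.\]
\end{MainLem}

The proof uses no curvature bound. We replace Hilbert spheres by nearby hypersurfaces, which we send to $\R^n\times\R^n$ using both the affine sphere of $\Omega$ and its dual. Their images turn out to be monotone in the sense of Minty \cite{Minty}, and hence have bounded area. This gives the upper bound. The lower bound comes from a degree argument.

\subsection{Volume growth of convex domains}

Define the \emph{eccentricity} $\Delta$ and the function $\Phi$ on $\Weyl$ by
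\[\Delta(a)=\sum_{i=1}^{n-1}\Big|a_i-\frac{a_0+a_n}{2}\Big|~,\qquad \Phi(a)=\sum_{i=1}^{n-1}\min(a_0-a_i,\,a_i-a_n)~.\]
Since $a_0-a_i$ increases with $i$ while $a_i-a_n$ decreases, we have
\begin{equation}\label{eq:Phi}
\Phi(a)=\min_k\varphi_k(a)=(n-1)\frac{a_0-a_n}{2}-\Delta(a)~.
\end{equation}
In an ellipsoid, $\mu(o,x)$ is a multiple of $(1,0,\dots,0,-1)$, so the eccentricity vanishes.

\begin{MainThm}\label{t:Weighted}
There exists $C$, depending only on $n$, such that for every proper convex domain $\Omega\subset\RP^n$, every $o\in\Omega$ and every $R\geq1$,
\[\frac1C\,e^{(n-1)R}\leq\int_{B(o,R)}e^{\Delta(\mu(o,x))}\,\mathrm{d}x\leq C\,e^{(n-1)R}~.\]
\end{MainThm}

As $\Delta\geq0$, the inequality on the right contains Tholozan's theorem. Taken together, the two inequalities say that eccentricity is the only cause of a loss of entropy. For instance, they give
\[\liminf_{x\to\partial\Omega}\frac{\Delta(\mu(o,x))}{d^H(o,x)}\ \leq\ n-1-\Ent(\Omega)\ \leq\ \limsup_{x\to\partial\Omega}\frac{\Delta(\mu(o,x))}{d^H(o,x)}~.\]

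We then solve the problem of Colbois and Verovic in each direction.

\begin{MainThm}\label{t:Directional}
For every large enough $r$, there exists $C=C(n,r)$ such that for all $a\in\Weyl$,
\[\frac1C\,e^{\Phi(a)}\leq\sup_{(\Omega,o)}\Vol\big\{x\in\Omega\ \big|\ \|\mu(o,x)-a\|\leq r\big\}\leq C\,e^{\Phi(a)}~,\]
where the supremum is over all pointed proper convex domains of $\RP^n$.
\end{MainThm}

\begin{rmk}
The closest earlier estimate that we know for general convex bodies is due to Arya, Arya, da Fonseca and Mount \cite{AAFM}. They bound the number of disjoint Macbeath regions of given width and volume by comparing a body with its polar. In our terms, this concerns upper bounds for the two extreme forms $\varphi_0$ and $\varphi_{n-1}$.
\end{rmk}

\subsection{Growth of discrete groups}

Let $\Gamma$ be a discrete subgroup of $\PGL(n+1,\R)$, and denote by $\mu(\gamma)$ the Cartan projection of $\gamma$.

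\begin{definition}[Quint, \cite{Quint}]
For an open cone $U$, let $\tau_U$ be the abscissa of convergence of $\sum_{\mu(\gamma)\in U}e^{-s\|\mu(\gamma)\|}$. The \emph{growth indicator} of $\Gamma$ is defined on $\Weyl\setminus\{0\}$ by
\[\psi_\Gamma(a)=\|a\|\inf_{U\ni a}\tau_U~.\]
\end{definition}

We say that $\Gamma$ \emph{divides} $\Omega$ if it preserves $\Omega$ with compact quotient.

\begin{MainThm}\label{t:Indicator}
If a discrete group $\Gamma$ preserves a proper convex domain $\Omega\subset\RP^n$, then
\[\psi_\Gamma\leq\Phi~.\]
If $\Gamma$ divides $\Omega$, then for each $k$ there exists $a\neq0$ with $\psi_\Gamma(a)=\varphi_k(a)$.
\end{MainThm}

Here $\Omega$ need not be strictly convex, and $\Gamma$ need not be Anosov or Zariski dense. Under a hyperbolicity assumption there is a converse. Following \cite{DGK}, an infinite discrete group is \emph{strongly convex cocompact} if it preserves a strictly convex domain $\Omega$ with $\mathcal C^1$ boundary and acts cocompactly on the non-empty convex hull of its limit set in $\Omega$. Groups dividing a strictly convex domain are examples \cite{Benoist}. Let $\delta_k(\Gamma)$ be the abscissa of convergence of $\sum_\gamma e^{-s\varphi_k(\mu(\gamma))}$.

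\begin{MainThm}\label{t:Cocompact}
Let $\Gamma$ be strongly convex cocompact in $\Omega$. If $\Gamma$ divides $\Omega$, then $\delta_k(\Gamma)=1$ for all $k$. Otherwise, $\delta_k(\Gamma)<1$ for all $k$.
\end{MainThm}

For a closed strictly convex projective manifold, $\varphi_{n-1}$ is the logarithm of the unstable Jacobian of the geodesic flow. This underlies Crampon's argument \cite{Crampon}. Potrie and Sambarino \cite{PotrieSambarino} deduced from the theory of SRB measures that $\varphi_{n-1}$ and its dual $\varphi_0$ have entropy one. Pozzetti, Sambarino and Wienhard \cite{PSW} proved a similar statement for Anosov groups with Lipschitz limit set. What is new here is the treatment of the intermediate forms and the absence of any dynamical hypothesis in theorem \ref{t:Indicator}.

\subsection{Length spectra in higher dimension}

Let $\lambda(g)\in\Weyl$ be the list of the logarithms of the moduli of the eigenvalues of $g$. A representation $\rho$ into $\PGL(n+1,\R)$ has $n$ length spectra
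\[L^k_\rho(\gamma)=\varphi_k\big(\lambda(\rho(\gamma))\big)~.\]
For the holonomy of a hyperbolic manifold, each of them is $n-1$ times the hyperbolic length. Our estimates show that none of the spectra of a closed strictly convex projective manifold can be uniformly shortened, even by changing the dimension.

\begin{MainCoro}\label{c:Spectrum}
Let $j:\Gamma\to\PGL(n+1,\R)$ and $\rho:\Gamma\to\PGL(m+1,\R)$ be discrete and faithful, with $m,n\geq2$. Assume that $j(\Gamma)$ divides a strictly convex domain, and that $\rho$ is irreducible and preserves a proper convex domain. Then for $k<m$ and $l<n$, there is no $c<1$ such that
\[L^k_\rho\leq c\,L^l_j~.\]
\end{MainCoro}

The analogous statement for the simple roots of two Hitchin representations is due to Deroin and Tholozan (see the introduction of \cite{PotrieSambarino}).

Our results for groups are less complete than those for domains. Theorem \ref{t:Indicator} shows that none of the $n$ linear bounds can be lowered, but for $n\geq3$ we do not know whether discrete groups come arbitrarily close to $\Phi$ in every direction. We also do not settle Crampon's question \cite{Crampon} on the infimum of the entropy of closed strictly convex projective manifolds.

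\subsection{Content of the article}

Section \ref{s:Prelim} introduces the vector distance. Lemma \ref{l:Main} and theorems \ref{t:Weighted} and \ref{t:Directional} are proved in section \ref{s:Volume}. Section \ref{s:Groups} deals with discrete groups.

\section{The affine sphere and the vector distance}\label{s:Prelim}

Until section \ref{s:Groups}, the constants implied by $\lesssim$, $\asymp$ and $O(1)$ depend only on $n$.

\subsection{The affine sphere}

Let $\Cone\subset V=\R^{n+1}$ be one of the two open convex cones over $\Omega$. By a theorem of Cheng and Yau \cite{ChengYau}, $\Cone$ contains a unique hyperbolic affine sphere of affine curvature $-1$ asymptotic to $\partial\Cone$. It is the image of a smooth section $\xi:\Omega\to\Cone$. We recall the properties that we need (see \cite{BenoistHulin, Tholozan}).

We identify $T_x\Omega$ with the linear hyperplane $T_x\subset V$ tangent to the affine sphere at $\xi(x)$. Let $\xi^*(x)\in V^*$ be the form equal to $1$ on $\xi(x)$ and to $0$ on $T_x$. The affine sphere bounds a convex set which does not contain the origin, so
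\begin{equation}\label{eq:Beta}
\beta(x,y):=\langle\xi^*(x),\xi(y)\rangle\geq1\quad\text{for all }x,y\in\Omega~.
\end{equation}
The \emph{Blaschke metric} is $h^B(X,Y)=-\langle \mathrm{d}\xi^*(X),Y\rangle$. If $x_t$ is a smooth path with $x_0=x$ and initial velocity $X$, then both $\beta(x,x_t)$ and $\beta(x_t,x)$ are equal to
\begin{equation}\label{eq:Taylor}
1+\tfrac12 h^B(X,X)\,t^2+o(t^2)~.
\end{equation}

Extend $h^B$ to a Euclidean norm $|\cdot|_x$ on $V$ for which $\xi(x)$ is a unit vector orthogonal to $T_x$. We use the same notation for the dual norm. The equation of affine spheres states that the volume of the unit ball of $|\cdot|_x$ depends neither on $x$ nor on $\Omega$. Note that $\mathrm{d}\xi^*$ maps $T_x$ isometrically onto the orthogonal of $\xi^*(x)$.

\begin{CiteThm}[Benoist--Hulin, \cite{BenoistHulin}]\label{t:BH}
Let $h^H$ be the square of the Hilbert norm. There exists $C_n\geq1$ such that $C_n^{-1}h^H\leq h^B\leq C_nh^H$ on every proper convex domain of $\RP^n$.
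\end{CiteThm}

\begin{proposition}[Tholozan, {\cite[section 2.1]{Tholozan}}]\label{p:Tholozan}
Parametrize the affine sphere over a chord of $\Omega$ by $\xi(t)=e^{\alpha(t)}(e^{t}\mathbf e_1+e^{-t}\mathbf e_2)$, where $\mathbf e_1,\mathbf e_2\in\partial\Cone$, so that $t$ is the Hilbert arclength. Then $\alpha'^2\leq1-1/C_n$.
\end{proposition}

It follows that $\Cone$ looks uniformly round in each of the norms $|\cdot|_x$.

\begin{proposition}\label{p:Round}
There exists $K=K(n)\geq 1$ such that, for every $x$, the set $\{X\in T_x\mid\xi(x)+X\in\Cone\}$ lies between the open balls of radii $1/K$ and $K$. Consequently:
\begin{itemize}
\item[(a)] $|v|_x\asymp\langle\xi^*(x),v\rangle$ for $v\in\overline\Cone$, and $|\ell|_x\asymp\langle\ell,\xi(x)\rangle$ for every form $\ell$ which is non-negative on $\Cone$;
\item[(b)] the set $I_x=\{v\mid\xi(x)\pm v\in\overline\Cone\}$ lies between two balls of $|\cdot|_x$ of radii $\asymp1$.
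\end{itemize}
\end{proposition}

\begin{proof}
In the notation of proposition \ref{p:Tholozan}, for $s\geq0$ the vector $\xi+s\xi'$ belongs to $\Cone$ if and only if $s<1/(1-\alpha')$. This bound lies in $[1/2,2C_n]$, and $C_n^{-1/2}\leq|\xi'|_x\leq C_n^{1/2}$ by theorem \ref{t:BH}. So $K=2C_n^{3/2}$ is suitable.

Hence $\Cone$ and its dual cone both lie between two fixed round cones, which gives (a) and the inner ball in (b). If $v\in I_x$, then (a) gives $|\xi(x)\pm v|_x\lesssim\langle\xi^*(x),\xi(x)\pm v\rangle\leq2$.
\end{proof}

In particular, Hilbert balls of radius $r$ have their volume between two positive constants depending only on $n$ and $r$. Indeed, in the affine chart $\xi(x)+T_x$, the Hilbert metric is uniformly comparable to the Euclidean one on $B(x,r)$.

\subsection{The vector distance}\label{ss:VectorDistance}

\begin{definition}
The \emph{vector distance} $\mu(o,x)=(\mu_0\geq\dots\geq\mu_n)$ is the list of the logarithms of the singular values of the identity map $(V,|\cdot|_x)\to(V,|\cdot|_o)$.
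\end{definition}

It belongs to $\Weyl$ because the two unit balls have the same volume. Once $o$ is fixed, we set
\[f(x)=\beta(o,x)~,\qquad f^*(x)=\beta(x,o)~,\qquad F=ff^*~.\]

\begin{proposition}\label{p:Extreme}
We have $e^{\mu_0}\asymp f(x)$, $e^{-\mu_n}\asymp f^*(x)$ and
\[d^H(o,x)=\tfrac12\log F(x)+O(1)=\tfrac12(\mu_0-\mu_n)+O(1)~.\]
\end{proposition}

\begin{proof}
Clearly $e^{\mu_0}\geq|\xi(x)|_o\geq f(x)$. If $v\in I_x$, then $|\xi(x)\pm v|_o\lesssim\langle\xi^*(o),\xi(x)\pm v\rangle\leq2f(x)$, so $e^{\mu_0}\lesssim f(x)$. Exchanging $o$ and $x$ gives the second estimate.

Finally, $d^H(o,x)=\frac12\log(MM')$, where $M=\inf\{t\mid t\xi(o)-\xi(x)\in\overline\Cone\}$ and $M'$ is obtained by exchanging $o$ and $x$. We have $f(x)\leq M\lesssim|\xi(x)|_o\asymp f(x)$, and likewise $M'\asymp f^*(x)$.
\end{proof}

Thus the norms $|\cdot|_x$ and $|\cdot|_y$ are comparable when $d^H(x,y)$ is bounded, and then $\mu(o,x)-\mu(o,y)$ is bounded too.

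We will compute singular values with the following elementary fact.

\begin{lemma}\label{l:Interlacing}
Let $g:W\to W'$ be an isomorphism of Euclidean spaces with singular values $s_0\geq\dots\geq s_m$, and let $c>0$.
\begin{itemize}
\item[(i)] If $v\neq0$ and $|gv|\geq c\,s_0|v|$, then the singular values $t_1\geq\dots\geq t_m$ of the induced map $W/\R v\to W'/\R gv$ satisfy $s_i\leq t_i\leq s_i/c$.
\item[(ii)] If $H$ is a hyperplane and $|\det g_{|H}|\geq c\,s_0\cdots s_{m-1}$, then the singular values $t_0\geq\dots\geq t_{m-1}$ of $g_{|H}$ satisfy $c\,s_i\leq t_i\leq s_i$.
\end{itemize}
\end{lemma}

\begin{proof}
Interlacing gives $t_i\geq s_i$ in the first case and $t_i\leq s_i$ in the second. The opposite inequalities follow by comparing products, since in the first case $t_1\cdots t_m=s_0\cdots s_m\,|v|/|gv|$.
\end{proof}

\section{Volume growth}\label{s:Volume}

\subsection{Proof of the main lemma}

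Fix $o\in\Omega$. Let $E$ be the Euclidean space $T_o$. We identify $E$ with its dual, that is, with the space of forms vanishing on $\xi(o)$. Define $p,q:\Omega\to E$ by
\[p(x)=\frac{\xi(x)}{f(x)}-\xi(o)~,\qquad q(x)=\xi^*(o)-\frac{\xi^*(x)}{f^*(x)}~.\]
The map $p$ is an affine chart. Proposition \ref{p:Round} gives $|p|\leq K$ and $|q|\leq K$. Expanding the pairing, we find
\begin{equation}\label{eq:Pairing}
\langle q(x),p(y)\rangle=1-\frac{\beta(x,y)}{f^*(x)f(y)}~.
\end{equation}

We work on the level sets
\[\Sigma_T=\{x\in\Omega\mid F(x)=T\}~,\qquad T\geq2~.\]
They are compact by proposition \ref{p:Extreme}, and $\langle p,q\rangle=1-1/T\geq1/2$ on $\Sigma_T$.

\begin{lemma}\label{l:Monotone}
For $x,y\in\Sigma_T$, we have $\langle q(x)-q(y),p(x)-p(y)\rangle\geq0$. If $X$ is the velocity of a smooth path in $\Sigma_T$, then
\[\langle \mathrm{d}q(X),\mathrm{d}p(X)\rangle\geq\frac1T\,h^B(X,X)~.\]
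\end{lemma}

\begin{proof}
By \eqref{eq:Pairing} and the inequality of arithmetic and geometric means,
\begin{align*}
\langle q(x)-q(y),p(x)-p(y)\rangle&=\frac{\beta(x,y)}{f^*(x)f(y)}+\frac{\beta(y,x)}{f^*(y)f(x)}-\frac2T\\
&\geq\frac2T\Big(\sqrt{\beta(x,y)\beta(y,x)}-1\Big)~.
\end{align*}
We conclude with \eqref{eq:Beta} and \eqref{eq:Taylor}.
\end{proof}

\begin{lemma}\label{l:Singular}
Where $F\geq2$, the Blaschke norm of $\mathrm{d}\log F$ is $\asymp1$. In particular, $\Sigma_T$ is a smooth hypersurface. Moreover, at a point $x\in\Sigma_T$, with $\mu=\mu(o,x)$:
\begin{itemize}
\item[(a)] the singular values of $\mathrm{d}p$ are $\asymp e^{\mu_i-\mu_0}$, $1\leq i\leq n$;
\item[(b)] the singular values of $\mathrm{d}q$ are $\asymp e^{\mu_n-\mu_i}$, $0\leq i\leq n-1$;
\item[(c)] the singular values of $\mathrm{d}p$ restricted to $T_x\Sigma_T$ are $\asymp e^{\mu_i-\mu_0}$, $1\leq i\leq n-1$.
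\end{itemize}
\end{lemma}

\begin{proof}
By proposition \ref{p:Round}, $|\mathrm{d}f|\leq|\xi^*(o)|_x\lesssim f$ and $|\mathrm{d}f^*|\leq|\xi(o)|_x\lesssim f^*$. So $|\mathrm{d}\log F|\lesssim1$. The vector $N=\xi(x)-\xi(o)/f^*$ belongs to $T_x$ and satisfies $|N|_x\lesssim1$. Since $\xi(o)=f^*(\xi(x)-N)$, we get
\[\mathrm{d}\log f(N)=1-\frac1F~,\qquad \mathrm{d}\log f^*(N)=h^B(N,N)~.\]
Hence $\mathrm{d}\log F(N)\geq1/2$, which proves the first assertion.

The vector $f\,\mathrm{d}p(X)$ is the projection of $X$ to $E$ along $\xi(x)$. The natural map $T_x\to V/\R\xi(x)$ is an isometry for $|\cdot|_x$. The natural map $E\to V/\R\xi(x)$ is uniformly bi-Lipschitz for $|\cdot|_o$, because $|\xi(x)|_o\asymp\langle\xi^*(o),\xi(x)\rangle$. As $|\xi(x)|_o\asymp f\asymp e^{\mu_0}$, lemma \ref{l:Interlacing}\,(i) gives (a).

Similarly, $-f^*\mathrm{d}q(X)$ is the projection of $\mathrm{d}\xi^*(X)$ to $E$ along $\xi^*(x)$. The identity of $V^*$ has singular values $e^{-\mu_i}$, and $|\xi^*(x)|_o\asymp f^*\asymp e^{-\mu_n}$. The same argument gives (b).

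Finally, let $H=T_x\Sigma_T$. The distance from $N$ to $H$ is $\mathrm{d}\log F(N)/|\mathrm{d}\log F|\gtrsim1$, and $\mathrm{d}p(N)=p/F$ has norm $\lesssim e^{\mu_n-\mu_0}$. Therefore
\[|\det \mathrm{d}p_{|H}|\gtrsim\frac{|\det \mathrm{d}p|}{|\mathrm{d}p(N)|}\gtrsim\prod_{i=1}^{n-1}e^{\mu_i-\mu_0}~,\]
and (c) follows from lemma \ref{l:Interlacing}\,(ii).
\end{proof}

We now integrate over $\Sigma_T$ with respect to the Blaschke area.

\begin{proposition}\label{p:Upper}
For all $T\geq2$ and all $k$, we have $\int_{\Sigma_T}e^{-\varphi_k(\mu(o,x))}\lesssim1$.
\end{proposition}

\begin{proof}
Consider the embedding $\iota=(p,q):\Sigma_T\to E\times E$. We show that its image has bounded area and that its Jacobian is $\gtrsim e^{-\varphi_k}$.

Set $u=p+q$ and $v=p-q$. Both have norm at most $2K$, and $|u|^2=|v|^2+4(1-1/T)$ on $\Sigma_T$. So $|u|$ is a $\theta$-Lipschitz function of $|v|$, where $\theta=2K/\sqrt{4K^2+2}<1$. Let $(u,v)$ and $(u',v')$ be the values at two points of $\Sigma_T$. Lemma \ref{l:Monotone} says that $|v-v'|\leq|u-u'|$. Hence
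\[|u-u'|\leq\big||u|-|u'|\big|+2K\Big|\frac u{|u|}-\frac{u'}{|u'|}\Big|\leq\theta|u-u'|+2K\Big|\frac u{|u|}-\frac{u'}{|u'|}\Big|~.\]
It follows that $u$ and $v$ are uniformly Lipschitz functions of $u/|u|$. Thus $\iota(\Sigma_T)$ is the image of a subset of the unit sphere of $E$ by a uniformly Lipschitz map, and its area is $\lesssim1$.

Now choose an orthonormal basis $X_1,\dots,X_{n-1}$ of $T_x\Sigma_T$ such that $\mathrm{d}p(X_i)=s_i\epsilon_i$, with $(\epsilon_i)$ orthonormal and $s_1\geq\dots\geq s_{n-1}>0$. The Jacobian of $\iota$ is at least that of its orthogonal projection
\[X\longmapsto\Big(\big(\langle \mathrm{d}p(X),\epsilon_i\rangle\big)_{i\leq k},\ \big(\langle \mathrm{d}q(X),\epsilon_i\rangle\big)_{i>k}\Big)~.\]
The matrix of this map is block triangular, with determinant
\[\frac{s_1\cdots s_k}{s_{k+1}\cdots s_{n-1}}\ \det\big(\langle \mathrm{d}q(X_j),\mathrm{d}p(X_i)\rangle\big)_{i,j>k}~.\]
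By lemma \ref{l:Monotone}, all the singular values of the last matrix are at least $1/T\asymp e^{\mu_n-\mu_0}$. Since $s_i\asymp e^{\mu_i-\mu_0}$, the Jacobian of $\iota$ is at least
\[\prod_{i\leq k}s_i\ \prod_{i>k}\frac1{Ts_i}\ \asymp\ e^{-\varphi_k(\mu)}~.\qedhere\]
\end{proof}

\begin{proposition}\label{p:Lower}
For all $T\geq2$ and all $k$, we have $\int_{\Sigma_T}e^{-\varphi_k(\mu(o,x))}\gtrsim1$.
\end{proposition}

\begin{proof}
Choose an orthogonal splitting $E=E_1\oplus E_2$ with $\dim E_1=k+1$, and write $p=p_1+p_2$ and $q=q_1+q_2$. Let $D$ be the closed ball of radius $1/(4K)$ in $E_2$. For $b\in D$ and $t\in[0,1]$, define on $\Sigma_T$
\[Z_t=p_1+(1-t)(q_2-b)+tp_2~.\]
This map does not vanish. Indeed, where $p_1=0$ we have $\langle p_2,q_2\rangle\geq1/2$, and so $\langle Z_t,p_2\rangle\geq(1-t)/4+t|p_2|^2>0$.

The hypersurface $p(\Sigma_T)$ bounds the compact domain $p(\{F\leq T\})$, whose interior contains $0$. Hence $Z_1/|Z_1|=p/|p|$ has degree $1$. By homotopy, $Z_0/|Z_0|$ is surjective. So for every unit vector $w\in E_1$, there is a point of $\Sigma_T$ at which $q_2=b$ and $p_1$ is a positive multiple of $w$. At this point $\langle p_1,q_1\rangle\geq1/2-\langle p_2,b\rangle\geq1/4$, whence $|p_1|\geq1/(4K)$.

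We have shown that the image of $\{|p_1|\geq1/(4K)\}$ by the map $(p_1/|p_1|,\,q_2)$ contains $\mathbb S^k\times D$, whose $(n-1)$-dimensional measure is $\asymp1$. On $\{|p_1|\geq1/(4K)\}$, the Jacobian of this map is
\[\lesssim\|\Lambda^k\mathrm{d}p\|\,\|\Lambda^{n-1-k}\mathrm{d}q\|\asymp\prod_{i=1}^ke^{\mu_i-\mu_0}\prod_{i=k+1}^{n-1}e^{\mu_n-\mu_i}=e^{-\varphi_k(\mu)}~,\]
by lemma \ref{l:Singular}. The area formula concludes the proof.
\end{proof}

\begin{proof}[Proof of lemma \ref{l:Main}]
Since $|\mathrm{d}\log F|\asymp1$, the coarea formula and the last two propositions give, for $2\leq T_1<T_2$,
\[\int_{T_1\leq F\leq T_2}e^{-\varphi_k(\mu(o,x))}\,\mathrm{d}x\asymp\log(T_2/T_1)~.\]
Let $c=c(n)$ be a bound for $|d^H(o,\cdot)-\frac12\log F|$, and take $r=2c+2$. The annulus $\{R\leq d^H(o,\cdot)\leq R+r\}$ contains $\{R+c+1\leq\frac12\log F\leq R+c+2\}$, which gives the lower bound. It is contained in $\{R-c\leq\frac12\log F\leq R+r+c\}$. This gives the upper bound, because $\varphi_k\geq0$ and $\{F\leq2\}$ has bounded volume.
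\end{proof}

\subsection{Weighted volume of balls}

\begin{proof}[Proof of theorem \ref{t:Weighted}]
Since $e^{-\Phi}=\max_ke^{-\varphi_k}$, lemma \ref{l:Main} remains true with $\Phi$ in place of $\varphi_k$. By \eqref{eq:Phi} and proposition \ref{p:Extreme},
\[e^{\Delta(\mu(o,x))}\asymp e^{(n-1)d^H(o,x)}\,e^{-\Phi(\mu(o,x))}~.\]
So the integral of $e^\Delta$ over the annulus of radii $R$ and $R+r$ is $\asymp e^{(n-1)R}$. We obtain the upper bound by covering $B(o,R)$ with such annuli and summing a geometric series. For the lower bound, we keep only the outermost annulus if $R\geq r$, and the ball $B(o,1)$ if $1\leq R<r$.
\end{proof}

\subsection{Maximal growth in a given direction}

\begin{proof}[Proof of theorem \ref{t:Directional}]
The set $\{\|\mu(o,x)-a\|\leq r\}$ is covered by a bounded number of the annuli of lemma \ref{l:Main}, and $\Phi(\mu(o,x))-\Phi(a)$ is bounded on it. This proves the upper bound.

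For the lower bound, we use the affine chart $[1:y:z]$, with $y\in\R^{n-1}$ and $z\in\R$. Say that a convex function $\phi\geq0$ on $\R^{n-1}$ is \emph{normalized} if $\phi(y)\geq|y|-5n$ everywhere and $\phi\leq7n$ on $[-1,1]^{n-1}$. Its strict epigraph is then a proper convex domain containing $o=[1:0:8n]$. The cone over this domain contains a fixed ball around $(1,0,8n)$ and lies in a fixed proper cone. By proposition \ref{p:Round}\,(b), the norm $|\cdot|_o$ is comparable to a multiple of the standard norm, and this multiple is $\asymp1$ because the volume of the unit ball is prescribed. Moreover, the box $U=\{|y_i|<\frac12,\ |z-8n|<\frac12\}$ has Hilbert diameter $\lesssim1$ and volume $\gtrsim1$.

Given $a\in\Weyl$, set for $1\leq i\leq n-1$
\[w_i=e^{a_i-a_0}~,\qquad\eta=e^{a_n-a_0}~,\qquad l_i=\max(w_i,\eta/w_i)\leq1~.\]
Then $\prod_il_i=e^{-\Phi(a)}$. Let $\phi_i$ be the $\mathcal C^1$ function with $\phi_i(0)=\phi_i'(0)=0$ whose second derivative is $4l_i$-periodic, equal to $\eta/w_i^2$ on $[-w_i,w_i]$ and to $1$ on the rest of the period. It is even and convex. The mean of $\phi_i''$ lies in $[\frac12,\frac32]$, so $\frac12(t-4)\leq\phi_i'(t)\leq\frac32(t+4)$ for $t\geq0$. Hence $\phi(y)=\sum_i\phi_i(y_i)$ is normalized. Let $\Omega$ be its strict epigraph.

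For $c\in[-1,1]^{n-1}$ with $c_i\in4l_i\Z$, consider
\[g_c(y,z)=\Big((c_i+w_iy_i)_i,\ \ \eta z+\phi(c)+\sum_i\phi_i'(c_i)w_iy_i\Big)~.\]
As a matrix, $g_c$ is the product of a unipotent matrix with bounded entries and of $\mathrm{diag}(e^{a_0},\dots,e^{a_n})$. By periodicity, $g_c^{-1}\Omega$ is the strict epigraph of $\eta^{-1}\sum_i\phi_i(w_iy_i)$. Each term of this sum is convex and equals $y_i^2/2$ on $[-1,1]$, so this function is normalized too.

It follows that $|v|_o\asymp|v|$ and $|v|_{g_co}\asymp|g_c^{-1}v|$ in $\Omega$. Therefore $\mu(o,x)=a+O(1)$ for all $x\in g_cU$. The sets $g_cU$ are disjoint and have volume $\gtrsim1$, and there are at least $\prod_i(4l_i)^{-1}\asymp e^{\Phi(a)}$ of them.
\end{proof}

\section{Discrete groups preserving a convex domain}\label{s:Groups}

Let $\Gamma$ be a discrete group preserving $\Omega$. It acts properly on $\Omega$. We lift its elements to matrices of determinant $\pm1$ preserving $\Cone$. These preserve the affine sphere, so $\mu(o,\gamma o)$ is the Cartan projection of $\gamma$ with respect to $|\cdot|_o$. Changing the norm modifies the Cartan projection by a bounded amount, and we take $\mu(\gamma)=\mu(o,\gamma o)$. From now on, implied constants may depend on $\Gamma$ and $o$.

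\subsection{Proof of theorem \ref{t:Indicator}}

\begin{proposition}\label{p:Sums}
For $r$ large enough and $R\geq r$, set
\[Z_k(R)=\sum_{|d^H(o,\gamma o)-R|\leq r}e^{-\varphi_k(\mu(\gamma))}~.\]
Then $Z_k(R)\lesssim1$. If $\Gamma$ divides $\Omega$, then $Z_k(R)\asymp1$.
\end{proposition}

\begin{proof}
Let $B$ be a ball centered at $o$. The integral of $e^{-\varphi_k(\mu(o,x))}$ over $\gamma B$ is $\asymp e^{-\varphi_k(\mu(\gamma))}$. By properness, each point lies in a bounded number of translates of $B$. If $\Gamma$ divides $\Omega$, we choose $B$ so that its translates cover $\Omega$. Both estimates now follow from lemma \ref{l:Main}.
\end{proof}

\begin{proof}[Proof of theorem \ref{t:Indicator}]
By propositions \ref{p:Sums} and \ref{p:Extreme}, the series $\sum_\gamma e^{-\Phi(\mu(\gamma))-\varepsilon\|\mu(\gamma)\|}$ converges for every $\varepsilon>0$. Let $a$ be a unit vector and $U$ an open cone around $a$ on which $\Phi\leq(\Phi(a)+\varepsilon)\|\cdot\|$. Then $\tau_U\leq\Phi(a)+2\varepsilon$. Hence $\psi_\Gamma\leq\Phi$.

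Assume that $\psi_\Gamma(a)<\varphi_k(a)$ for every unit vector $a\in\Weyl$. Each such $a$ then lies in an open cone $U$ on which $\varphi_k\geq s\|\cdot\|$ for some $s>\tau_U$. Finitely many of these cones cover $\Weyl\setminus\{0\}$, so $\sum_\gamma e^{-\varphi_k(\mu(\gamma))}$ converges. By proposition \ref{p:Sums}, $\Gamma$ does not divide $\Omega$.
\end{proof}

\subsection{Proof of theorem \ref{t:Cocompact}}

Let $\Gamma$ be strongly convex cocompact in $\Omega$, with limit set $\Lambda$. Denote the word length by $|\gamma|$.

\begin{CiteThm}[Danciger--Gu\'eritaud--Kassel, \cite{DGK}]
The group $\Gamma$ is word hyperbolic and projective Anosov. In particular, there are $\varepsilon,C>0$ such that $\mu_0(\gamma)-\mu_1(\gamma)$ and $\mu_{n-1}(\gamma)-\mu_n(\gamma)$ are at least $\varepsilon|\gamma|-C$.
\end{CiteThm}

So $\varphi_k(\mu(\gamma))$, $d^H(o,\gamma o)$ and $|\gamma|$ are comparable up to additive constants. Proposition \ref{p:Sums} then gives $\delta_k(\Gamma)=1$ when $\Gamma$ divides $\Omega$. The other case follows from the next two lemmas.

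\begin{lemma}
If $\Gamma$ does not divide $\Omega$, then $\sum_\gamma e^{-\varphi_k(\mu(\gamma))}<\infty$.
\end{lemma}

\begin{proof}
We first build an invariant convex body with a smooth piece in its boundary. Work in the chart $E$. The convex hull of $\Lambda$ does not contain $\Omega$. So we can find a small closed ellipsoid $B\subset\Omega$, disjoint from this hull, whose translates are pairwise disjoint. These translates accumulate only on $\Lambda$, by strict convexity. Let $Q$ be the convex hull of the compact set $\Gamma B\cup\Lambda$.

The linear functions whose minimum on $Q$ is smaller than their minimum on $\Lambda$ form a non-empty open set. A generic one reaches its minimum at a single point, which lies in a translate of $B$. We rename this translate $B$. All nearby linear functions reach their minimum on $Q$ only in $B$. We thus obtain a closed disc $\Pi\subset\partial B\cap\partial Q$, of dimension $n-1$, whose tangent hyperplanes support $Q$ and miss the compact set $(\Gamma B\cup\Lambda)\setminus B$. These properties do not depend on the chart, so we may now move the base point $o$ to the interior of $B$.

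Write $|\cdot|=|\cdot|_o$. Represent a point of $\Pi$ by a unit vector $v\in\Cone$, and its tangent hyperplane by a unit form $\ell$ which is non-negative on the cone over $Q$. Let $\gamma\in\Gamma$, $\mu=\mu(\gamma)$ and $\gamma\ell=\ell\circ\gamma^{-1}$. Since $\Pi$ is compact in $\Omega$, we have $v-c\,\xi(o)\in\Cone$ for some uniform $c>0$. Hence
\[|\gamma v|\asymp\langle\xi^*(o),\gamma v\rangle\asymp e^{\mu_0}~.\]
Since the tangent hyperplanes of $\Pi$ miss the closure of $\Gamma o$, we also have
\[e^{-\mu_n}\geq|\gamma\ell|\geq\langle\ell,\gamma^{-1}\xi(o)\rangle\gtrsim|\gamma^{-1}\xi(o)|\asymp e^{-\mu_n}~.\]
The Jacobian of $\gamma$ on $\ker\ell$ is $|\gamma\ell|$. Applying lemma \ref{l:Interlacing}\,(ii) and then (i), we see that the map $\ker\ell/\R v\to\ker\gamma\ell/\R\gamma v$ has singular values $\asymp e^{\mu_i}$, $1\leq i\leq n-1$.

Parametrize $\gamma\Pi\subset E$ by $P(v)=\gamma v/\langle\xi^*(o),\gamma v\rangle-\xi(o)$, where $\Pi$ carries the spherical metric. As in lemma \ref{l:Singular}, the singular values of $\mathrm{d}P$ are $s_i\asymp e^{\mu_i-\mu_0}$. The distance from a nearby point $P(v')$ to the tangent hyperplane at $P(v)$ is at least
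\[\frac{\langle\ell,v'\rangle}{|\gamma\ell|\,\langle\xi^*(o),\gamma v'\rangle}\gtrsim e^{\mu_n-\mu_0}|v'-v|^2~,\]
because $B$ is an ellipsoid. So the second fundamental form $\mathrm{II}$ of $P$ is $\gtrsim e^{\mu_n-\mu_0}$ times the spherical metric. Let $\mathrm I$ be the first fundamental form and $\nu$ the outer unit normal. The Jacobian of $P+\nu$ is
\[\frac{\det(\mathrm I+\mathrm{II})}{\sqrt{\det\mathrm I}}\gtrsim\prod_{i=1}^{n-1}\Big(s_i+\frac{e^{\mu_n-\mu_0}}{s_i}\Big)\gtrsim e^{-\varphi_k(\mu)}~.\]
The map $P+\nu$ takes its values in the boundary of the $1$-neighbourhood of $Q$, and the nearest point projection to $Q$ sends $P+\nu$ back to $P$. So these maps are injective, and their images are disjoint for distinct $\gamma$. The boundary of a convex body has finite area, and the lemma follows.
\end{proof}

\begin{lemma}
If $\sum_\gamma e^{-\varphi_k(\mu(\gamma))}<\infty$, then $\delta_k(\Gamma)<1$.
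\end{lemma}

\begin{proof}
Let $\gamma=\gamma_1\gamma_2$ with $|\gamma|=|\gamma_1|+|\gamma_2|$. The convex hull of $\Lambda$ in $\Omega$ is a geodesic space quasi-isometric to $\Gamma$. By the Morse lemma, $d^H(o,\gamma o)=d^H(o,\gamma_1o)+d^H(o,\gamma_2o)+O(1)$. The functions $\mu_0$ and $-\mu_n$ are subadditive, and their sum is $2d^H+O(1)$. So each of them is additive on such products, up to a bounded error. Now
\[\varphi_k(\mu)=(k+1)\mu_0-(n-k)\mu_n-2(\mu_0+\dots+\mu_k)~,\]
and $\mu_0+\dots+\mu_k$ is subadditive, being the logarithm of the norm on $\Lambda^{k+1}V$. Hence $\varphi_k(\mu(\gamma))\geq\varphi_k(\mu(\gamma_1))+\varphi_k(\mu(\gamma_2))-O(1)$.

The sums $S_m=\sum_{|\gamma|=m}e^{-\varphi_k(\mu(\gamma))}$ therefore satisfy $S_{m+m'}\leq CS_mS_{m'}$. They tend to $0$, so $CS_m<1$ for some $m\geq1$, and they decay exponentially. Since $\varphi_k(\mu(\gamma))\lesssim|\gamma|$, the series $\sum_\gamma e^{-s\varphi_k(\mu(\gamma))}$ converges for some $s<1$.
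\end{proof}

\subsection{Length spectra}

We pass from eigenvalues to singular values with the following result.

\begin{CiteThm}[Abels--Margulis--Soifer, Benoist; see {\cite[theorem 4.12]{GGKW}}]\label{t:AMS}
Let $\sigma$ be a semisimple representation of $\Gamma$ into a real reductive group. There exist a finite set $A\subset\Gamma$ and $C>0$ such that every $\gamma\in\Gamma$ admits $\alpha\in A$ with $\|\lambda(\sigma(\gamma\alpha))-\mu(\sigma(\gamma))\|\leq C$.
\end{CiteThm}

\begin{proof}[Proof of corollary \ref{c:Spectrum}]
Assume that $L^k_\rho\leq cL^l_j$ with $0<c<1$. The representation $j$ is irreducible \cite{Benoist}, so theorem \ref{t:AMS} applies to the pair $(\rho,j)$. It gives
\[\varphi_k(\mu(\rho(\gamma)))\leq c\,\varphi_l(\mu(j(\gamma)))+O(1)~.\]
Let $\Gamma_R$ be the set of $\gamma$ such that $|d^H(o,j(\gamma)o)-R|\leq r$. For $R$ large and $\gamma\in\Gamma_R$, both $|\gamma|$ and $\varphi_l(\mu(j(\gamma)))$ are $\asymp R$. The lower bound of proposition \ref{p:Sums} for $j$ thus yields, for some $\varepsilon>0$,
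\[\sum_{\gamma\in\Gamma_R}e^{-\varphi_k(\mu(\rho(\gamma)))}\gtrsim e^{\varepsilon R}~.\]
On the other hand, the elements of $\rho(\Gamma_R)$ move a base point of the $\rho$-invariant domain by $O(R)$. The upper bound of proposition \ref{p:Sums} for $\rho$ shows that the same sum is $O(R)$, which is a contradiction.
\end{proof}

\end{document}
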